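\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\CC{\mathbb C}
\newcommand\OO{\mathcal O}
\newcommand\TT{\mathcal T}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\covol{covol}
\DeclareMathOperator\disc{disc}
\DeclareMathOperator\tr{tr}

\begin{document}

\title{Period lattices of curves and genus bounds for Jacobians
isogenous to products of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study when a product of many elliptic curves is isomorphic or isogenous to a
Jacobian. Suppose that the Jacobian of a complex curve of genus $g$ admits an
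isogeny of exponent $N$ onto a product of powers of pairwise non-isogenous
elliptic curves without complex multiplication. We prove that
$g\le\max\{g_0,N^9\}$, where $g_0$ is an absolute constant. More generally,
simple factors of bounded dimension and small discriminant which split off by
an isogeny of exponent at most $g^{1/9}$ account for only $O(g/\log g)$
dimensions of a Jacobian. The main tool is a lower bound for the covolumes of
sublattices of the period lattice, valid uniformly on the moduli space of
curves.
\end{abstract}

\section*{Introduction}

The Jacobian $JC$ of a smooth projective curve $C$ is called \emph{completely
decomposable} if there is an isogeny
\[
   \psi:JC\longrightarrow E_1^{n_1}\times\dots\times E_r^{n_r}
\]
with pairwise non-isogenous elliptic curves $E_i$. The \emph{exponent} of an
isogeny is the least positive integer which annihilates its kernel. Ekedahl and
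Serre \cite{ES} asked whether the genus of such curves is bounded. Over a fixed
finite field it is \cite{Serre}. Over the complex numbers the question is open,
and Auffarth \cite{Auffarth} has recently found an example of genus $1777$.

In genus two one knows precisely how the degree of an isogeny affects the
problem. Let $E_1$ and $E_2$ be elliptic curves without complex multiplication,
and let $d$ be the least degree of an isogeny between them. Kani \cite{Kani}
showed that $E_1\times E_2$ is a Jacobian for all but $21$ or $22$ values of
$d$, and Schmidt \cite{Schmidt} reproved this in the course of his study of
Seshadri constants on these surfaces. So a product of two isogenous curves
fails to be a Jacobian only when $d$ is small. For large genus, the known
results concern families. By Lu and Zuo \cite{LZ}, for $g>11$ no Shimura curve
parametrizing varieties isogenous to $g$-th powers of elliptic curves lies
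generically in the Torelli locus, and the preprint \cite{CO} proves Coleman's
finiteness conjecture for each $g\ge1000$. Statements of this kind do not
exclude isolated curves in any genus.

Our first result does exclude them, as long as the exponent is below a fixed
power of the genus.

\begin{introtheorem}\label{thm-elliptic}
There is an absolute constant $g_0$ with the following property. If the
Jacobian of a curve of genus $g$ admits an isogeny of exponent $N$ onto a
product of powers of pairwise non-isogenous elliptic curves without complex
multiplication, then
\[
   g\le\max\{g_0,N^9\}.
\]
In particular, if $E_1$ and $E_2$ have no complex multiplication and are joined
by an isogeny of degree $d$, then $E_1^a\times E_2^b$ is not a Jacobian for
$a+b>\max\{g_0,d^9\}$.
\end{introtheorem}

The bound depends neither on the elliptic curves nor on a field of definition,
and the isogeny need not be compatible with any polarization on the product.
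The second point is essential. Every positive definite unimodular lattice of
rank $g$ defines a principal polarization on $E^g$, which is irreducible when
the lattice is indecomposable (see \cite{Lange}). The minimum of such a lattice
can be of order $g$ \cite[Chap.~II]{MH}. In that case $E^g$ contains no
elliptic curve of small degree, and Castelnuovo's inequality by itself says
nothing.

We deduce Thm.~\ref{thm-elliptic} from a statement which allows factors of
higher dimension, arbitrary endomorphism algebras, and an arbitrary
complementary factor. For a principally polarized abelian variety $A$, let
$\disc(A)$ be the determinant of the form $\tr(x^\dagger y)$ on $\End(A)$,
where $\dagger$ is the Rosati involution and the trace is taken on $H^1(A,\Z)$.

\begin{introtheorem}\label{thm-general}
For every $k\ge1$ there are constants $c,\eta>0$ with the following property.
Let $C$ be a curve of genus $g\ge2$ and let
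\[
   \psi:JC\longrightarrow A_1^{n_1}\times\dots\times A_r^{n_r}\times B
\]
be an isogeny of exponent $N\le g^{1/9}$. Assume that the $A_i$ are pairwise
non-isogenous simple principally polarized abelian varieties with
$\dim A_i\le k$, $\disc(A_i)\le g^\eta$ and $\Hom(A_i,B)=0$. Then
\[
   \sum_{i=1}^r n_i\dim A_i\le c\,\frac{g}{\log g}\,.
\]
\end{introtheorem}

These theorems do not settle the question of Ekedahl and Serre. They show that
in any sequence of completely decomposable Jacobians of unbounded genus, the
exponents or the discriminants of the factors must grow like a power of the
genus. We have not tried to optimize the number $9$.

The method goes back to Buser and Sarnak \cite{BS}, who discovered that every
Jacobian has a period of squared length $O(\log g)$. Lazarsfeld
\cite{Lazarsfeld} related such lengths to Seshadri constants, and Balacheff,
Parlier and Sabourau \cite{BPS} produced many independent short periods. Short
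periods alone are not enough for us, because an elliptic curve close to the
cusp has very short periods of its own. We therefore also need to know that a
sublattice of the period lattice can have small covolume only if there are
correspondingly short periods.

\begin{introtheorem}\label{thm-lattice}
There is an absolute constant $c$ with the following property. Let $C$ be a
curve of genus $g\ge2$, and give $H^1(C,\R)$ the Hodge norm. Let $W$ be a
rational sub-Hodge structure of real dimension $2n$, and let
$\lambda_1\le\dots\le\lambda_{2n}$ be the successive minima of the orthogonal
projection of $H^1(C,\Z)$ to $W$.
\begin{enumerate}
\item[\rm(i)] Every subgroup $L\subset H^1(C,\Z)\cap W$ satisfies
$\covol(L)\ge e^{-cg}\prod_{j=1}^{2n}\min\{1,\lambda_j\}$.
\item[\rm(ii)] For $1\le m<n$ one has $\lambda_{n-m}\le c\,\frac gm\log g$.
\end{enumerate}
\end{introtheorem}

Part (i) is the main new ingredient. For arbitrary lattices, Minkowski's
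theorem gives such a bound only with $e^{-cg\log g}$ in place of $e^{-cg}$, and
the logarithm saved here is the one that appears in Thm.~\ref{thm-general}.
Part (ii) adapts the short-cycle argument of \cite{BPS} to sub-Hodge
structures.

All varieties are complex, and curves are smooth, projective and connected.


\section{Preliminaries}

Let $C$ be a curve of genus $g\ge2$. We identify $V=H^1(C,\R)=H^1(JC,\R)$ with
the space of real harmonic $1$-forms, and we write
\[
   H=H^1(C,\Z),\qquad \omega(u,v)=\int_C u\wedge v,\qquad |v|^2=\omega(v,*v).
\]
The first cohomology of any principally polarized abelian variety carries the
same structures. Note that $|u|=\max_{|v|=1}|\omega(u,v)|$. Hence integral
classes of norm less than $1$ span an $\omega$-isotropic subspace.

The covolume of a lattice is always taken in its real span. We use two
classical facts about a Euclidean lattice of rank $\rho$ (see \cite{Cassels}).
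The product of its successive minima is at most $c(\rho)$ times its covolume,
and it has a basis for which the product of the norms satisfies a bound of the
same form. Also, the successive minima of an orthogonal direct sum are those of
the summands, arranged in increasing order.

By a rational sub-Hodge structure we mean a $*$-stable subspace $W\subset V$
defined over $\Q$. Its orthogonal complement $W^\perp$ is the same for $\omega$
and for the Hodge norm, so it is again rational. We denote by $\pi:V\to W$ the
orthogonal projection. Then $\pi(H)$ is a lattice in $W$.

\begin{lemma}\label{covol-proj}
We have $\covol(H)=1$ and $\covol(\pi(H))\le1$.
\end{lemma}

\begin{proof}
On a $*$-stable subspace the Euclidean volume equals the symplectic volume. So
the covolume of a full lattice in it is the absolute value of the Pfaffian of
$\omega$ on that lattice. This is $1$ for $H$ and a positive integer for
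$H\cap W^\perp$. Now use
$\covol(H)=\covol(H\cap W^\perp)\covol(\pi(H))$.
\end{proof}

The algebraic input is the following standard consequence of Castelnuovo's
inequality.

\begin{lemma}\label{castelnuovo}
Let $f_j:C\to(A_j,\Theta_j)$ be finitely many morphisms to principally
polarized abelian varieties with $\deg f_j^*\Theta_j\le\delta$. Then
$\sum_j f_j^*H^1(A_j,\R)$ has dimension at most $18\delta^2$.
\end{lemma}

\begin{proof}
We may assume that the $f_j$ are non-constant. As $3\Theta_j$ is very ample,
the function fields of the curves $f_j(C)$ generate a subfield
$F=\CC(h_1,\dots,h_l)$ of $\CC(C)$, where the $h_i$ are non-constant functions
of degree at most $D=3\delta$. All $f_j$ factor through the curve with function
field $F$. It is thus enough to show that $F$ has genus at most $D^2$.

Let $F_i=\CC(h_1,\dots,h_i)$ have genus $g_i$, and put $m_i=[\CC(C):F_i]$,
$d_i=m_{i-1}/m_i$ and $e_i=[F_i:\CC(h_i)]$. Castelnuovo's inequality
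\cite[Thm.~3.11.3]{Stichtenoth} says that
$g_i\le d_ig_{i-1}+(d_i-1)(e_i-1)$. Since $m_ie_i\le D$, we get
\[
   m_i(g_i-1)\le m_{i-1}(g_{i-1}-1)+(d_i-1)D.
\]
Moreover $g_1=0$ and $\sum_{i\ge2}(d_i-1)\le\prod_{i\ge2}d_i-1\le D-1$.
Therefore $g_l\le1+D(D-1)\le D^2$.
\end{proof}

Finally we need a weak form of a theorem of Bollob\'as and Szemer\'edi
\cite{BSz}. Graphs may have loops and multiple edges.

\begin{lemma}\label{girth}
Let $G$ be a graph with at most $q$ edges, and let $m\ge1$. The cycles of
length at most $\frac{4q}{m}(\log_2q+1)$ span a subspace of codimension less
than $m$ in $H_1(G,\R)$.
\end{lemma}

\begin{proof}
It suffices to find one such cycle whenever $b_1(G)\ge m$. Indeed, we can then
delete an edge of this cycle and repeat, and the cycles obtained in this way
are linearly independent.

So let $b_1(G)\ge m$ and $s=\lfloor q/m\rfloor+1\le 2q/m$. As long as possible,
delete vertices of degree at most $1$, and paths of $s$ edges whose inner
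vertices have degree $2$. The first operation preserves $b_1$. The second
lowers it by at most $1$ and occurs at most $q/s<m$ times. Hence a non-empty
graph remains. If one of its components is a cycle, this cycle has length at
most $s$. Otherwise, suppressing the vertices of degree $2$ gives a graph with
at most $q$ vertices, all of degree at least $3$. That graph has a cycle of
length at most $2\log_2q+2$, and each of its edges consists of at most $s$
edges of $G$.
\end{proof}


\section{A weighted graph on $C$}

In this section and the next, $c$ denotes positive absolute constants whose
value may change from line to line.

We give $C$ its hyperbolic metric. Let $\gamma_1,\dots,\gamma_p$ be the simple
closed geodesics of length $\ell_i\le2\operatorname{arsinh}1$. We recall the
collar theorem \cite[Thms.~4.1.1 and 4.1.6]{Buser}. One has $p\le3g-3$, and the
$\gamma_i$ have pairwise disjoint closed collars
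\[
   Z_i\cong[-r_i,r_i]\times\R/\Z,\qquad
   ds^2=d\rho^2+\ell_i^2\cosh^2\!\rho\;dx^2,\qquad
   \sinh r_i=\frac1{\sinh(\ell_i/2)}\,.
\]
On the complement $Y$ of their interiors, the injectivity radius of $C$ is at
least $\operatorname{arsinh}1>0.8$.

It follows that each boundary circle of $Z_i$ has length
$\ell_i\coth(\ell_i/2)<3$. Also, $Z_i$ is conformal to the flat cylinder
$\R/\Z\times[0,M_i]$, with coordinates $(x,y)$, where
\[
   M_i=\frac2{\ell_i}\arctan(\sinh r_i)\ge\frac{\pi}{2\ell_i}>\frac12\,.
\]
Let $u_i\in H$ be the Poincar\'e dual of $\gamma_i$. Since the $\gamma_i$ are
disjoint, the $u_i$ span an isotropic subspace.

We now define a graph $G$ together with a map $G\to C$. Its vertices form a
maximal subset of $Y$ with mutual distances at least $0.1$. Two distinct
vertices at distance at most $0.3$ are joined by the shortest geodesic between
them. We call these edges \emph{short} and give them weight $w(e)=1$. For each
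$i$ there is one further edge $b_i$. It consists of the arc
$\{0\}\times[0,M_i]$ across $Z_i$, prolonged at both ends to vertices by
geodesics of length at most $0.1$. Its weight is $w(b_i)=2M_i>1$. We orient all
edges arbitrarily. For $I\subset\{1,\dots,p\}$, let $G_I$ be the subgraph
formed by all vertices, all short edges, and the $b_i$ with $i\in I$.

\begin{proposition}\label{graph}
The graph $G$ is connected and has at most $cg$ edges. Moreover:
\begin{enumerate}
\item[\rm(i)] If $v\in V$ has zero integral over every cycle of $G_I$, then $v$
is a linear combination of the $u_i$ with $i\notin I$.
\item[\rm(ii)] For every edge $e$ and every $v\in V$ one has
$|\int_ev|\le c\sqrt{w(e)}\,|v|$.
\item[\rm(iii)] One has $|u_i|^2\le2/w(b_i)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The open discs of radius $0.05$ about the vertices are embedded and disjoint.
Comparing areas shows that there are at most $cg$ vertices and that each lies
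on at most $c$ short edges.

Take a path in $Y$, prolonged to vertices at both ends by geodesics of length
at most $0.1$. Cut the path into arcs of length at most $0.1$, and choose a
vertex within $0.1$ of each division point. Consecutive vertices are equal or
joined by a short edge, and each of the resulting quadrilaterals lies in an
embedded disc of radius $0.8$. So the path is homotopic in $C$ to a path of
short edges.

Put $C_I=Y\cup\bigcup_{i\in I}Z_i$. The collar $Z_i$ arises from
$\partial Z_i\cup(\{0\}\times[0,M_i])$ by attaching a $2$-cell. Hence every
loop in $C_I$ is freely homotopic in $C$ to a closed path in $G_I$. The same
argument, applied to paths in $C$, shows that $G$ is connected. A class $v$ as
in (i) therefore restricts to zero on $C_I$. Thus it comes from
$H^1(C,C_I)=\bigoplus_{i\notin I}H^1(Z_i,\partial Z_i)$, which proves (i).

A harmonic form $v$ is the real part of a holomorphic form. By the mean value
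inequality, its pointwise norm is at most $c|v|$ wherever the injectivity
radius is at least $\frac12$. This applies on the short edges, on the
prolongations, and on $\partial Z_i$. In particular (ii) holds for short edges.
For $b_i$, let $a(x)$ be the integral of $v$ over $\{x\}\times[0,M_i]$. By
Stokes' theorem, $a(x)-a(0)$ is a sum of two integrals over arcs of
$\partial Z_i$, so $|a(x)-a(0)|\le c|v|$. By the Cauchy--Schwarz inequality and
the conformal invariance of the $L^2$-norm,
$|\int_0^1a(x)\,dx|\le\sqrt{M_i}\,|v|$. Together these give (ii).

Finally, $\pm u_i$ is represented by the closed $L^2$-form which is $dy/M_i$ on
$Z_i$ and zero elsewhere. Its squared norm is $1/M_i$. The harmonic
representative minimizes the norm, so (iii) follows.
\end{proof}


\section{Sublattices of the period lattice}

\begin{proof}[Proof of Thm.~\ref{thm-lattice}\,(i)]
Build a spanning tree $T$ of $G$ by running through the edges in order of
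increasing weight and keeping each edge which does not close a cycle. For
$e\notin T$, let $z_e$ be the cycle contained in $T\cup\{e\}$. By construction,
all edges of $z_e$ have weight at most $w(e)$. Moreover, for each $t$ the
cycles $z_e$ with $w(e)<t$ generate the homology of the subgraph formed by the
edges of weight less than $t$. We regard $z_e$ as a linear form on $V$. These
forms take integer values on $H$, and by Prop.~\ref{graph}\,(i) their common
kernel is zero.

Let $v_1,\dots,v_l$ be a basis of $L$. Run through the edges $e\notin T$ in
order of increasing weight, and select $e$ if the restriction of $z_e$ to
$L_\R$ is linearly independent of those selected before. This gives $l$ edges
$e_1,\dots,e_l$. We number them so that their weights satisfy
$w_1\ge\dots\ge w_l$.

We first bound the covolume in terms of these weights. The determinant of
$(z_{e_i}(v_j))$ is a non-zero integer. By the Cauchy--Binet formula it equals
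\[
   \sum_S\epsilon_S\,\det\Big(\int_ev_j\Big)_{e\in S,\;1\le j\le l}\,.
\]
Here $S$ runs through the sets of $l$ edges of $G$, and $\epsilon_S$ is the
corresponding minor of the matrix which expresses $z_{e_1},\dots,z_{e_l}$ in
terms of edges. A matrix of fundamental cycles is totally unimodular
\cite[\S19.3]{Schrijver}, so $\epsilon_S\in\{0,\pm1\}$. If $\epsilon_S\ne0$,
the edges of $S$ can be numbered so that the $i$-th one lies on $z_{e_i}$.
Hence $\prod_{e\in S}w(e)\le w_1\cdots w_l$. By Hadamard's inequality and
Prop.~\ref{graph}\,(ii), each summand is then at most
$c^l\sqrt{w_1\cdots w_l}\,\covol(L)$ in absolute value. There are at most
$2^{cg}$ sets $S$, and $l\le2g$. Thus
\begin{equation}\label{eq-weights}
   \covol(L)\ge e^{-cg}\,(w_1\cdots w_l)^{-1/2}.
\end{equation}

Next we compare the weights with the successive minima. Fix $j$ with $w_j>1$.
At most $l-j$ of the selected edges have weight less than $w_j$. By the
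selection rule, the common kernel $U\subset L_\R$ of \emph{all} $z_e$ with
$w(e)<w_j$ has dimension at least $j$. The edges of weight less than $w_j$ form
a graph $G_I$. So Prop.~\ref{graph}\,(i) shows that $U$ lies in the span of the
$u_i$ with $w(b_i)\ge w_j$. As $U\subset W$, it also lies in the span of the
corresponding $\pi(u_i)$. Hence $j$ of these projections are linearly
independent, and $\lambda_j^2\le2/w_j$ by Prop.~\ref{graph}\,(iii).

We conclude that $1/w_j\ge\frac12\min\{1,\lambda_j^2\}$ for all $j\le l$, the
case $w_j=1$ being trivial. Inserting this into \eqref{eq-weights} proves the
assertion, since the factors $\min\{1,\lambda_j\}$ with $j>l$ are at most $1$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm-lattice}\,(ii)]
By Lemma~\ref{girth}, the cycles of $G_\emptyset$ of length at most
$c\frac gm\log g$ span a subspace of codimension less than $m$ in
$H_1(G_\emptyset,\R)$. Let $S\subset H$ be the set of Poincar\'e duals of their
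images in $C$. Prop.~\ref{graph}\,(ii) gives $|s|\le c\frac gm\log g$ for all
$s\in S$.

Let $W'$ be the space of all $v\in W$ with $\omega(s,v)=0$ for every $s\in S$.
The elements of $W'$ which vanish on all cycles of $G_\emptyset$ form a
subspace of codimension less than $m$ in $W'$. By Prop.~\ref{graph}\,(i) this
subspace lies in the span of the $u_i$. So it is isotropic in $W$ and has
dimension at most $n$. Hence $\dim W'\le n+m$. Now $\omega$ is non-degenerate
on $W$, and $\omega(s,v)=\omega(\pi(s),v)$ for $v\in W$. Therefore $\pi(S)$
spans a space of dimension at least $n-m$.
\end{proof}


\section{Lattices of homomorphisms}

In order to apply Thm.~\ref{thm-lattice} we have to describe the Hodge norm on
an isotypic component of $V$, with constants which do not depend on the periods
of the simple factor.

Let $A$ be a simple principally polarized abelian variety. We write $\OO$ for
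the ring of operators on $V_A=H^1(A,\R)$ induced by endomorphisms of $A$. The
Rosati involution is the adjoint with respect to the Hodge norm. We put
$|y|^2=\tr(y^\dagger y)$ for $y\in\OO_\R$, so that $|y\alpha|\le|y|\,|\alpha|$.
Since $\OO_\Q$ is a division algebra, the rank $\rho$ of $\OO$ divides
$2\dim A$. We write $2\dim A=\rho d$.

\begin{lemma}\label{reduction}
For each $k$ there is a constant $\kappa\ge1$ with the following property. If
$\dim A\le k$ and $K\ge\kappa\disc(A)^\kappa$, then there are
$\alpha_1,\dots,\alpha_d\in H^1(A,\Z)$ such that, with $s_a=|\alpha_a|^2$,
\begin{enumerate}
\item[\rm(i)] $\OO\alpha_1\oplus\dots\oplus\OO\alpha_d$ has index at most $K$
in $H^1(A,\Z)$,
\item[\rm(ii)] $K^{-1}\sum s_a|y_a|^2\le|\sum y_a\alpha_a|^2\le
K\sum s_a|y_a|^2$ for all $y_a\in\OO_\R$,
\item[\rm(iii)] $s_1\cdots s_d\ge1/K$,
\item[\rm(iv)] at most $d/2$ of the $s_a$ are less than $1/K$.
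\end{enumerate}
\end{lemma}

\begin{proof}
Call a quantity \emph{bounded} if it is at most $\kappa\disc(A)^\kappa$ for
some $\kappa$ depending only on $k$. The form on $\OO$ is integral, so non-zero
elements have norm at least $1$. Hence $\OO$ has a basis $x_1,\dots,x_\rho$ of
bounded norm. Its Gram matrix has bounded entries and determinant at least $1$,
so the inverse matrix is bounded as well.

Choose $\alpha_a$ inductively as a shortest vector of $H^1(A,\Z)$ outside
$\OO_\Q\alpha_1+\dots+\OO_\Q\alpha_{a-1}$. The $\rho d$ integral vectors
$x_b\alpha_a$ are linearly independent. The norm $|\alpha_a|$ is at most the
successive minimum of $H^1(A,\Z)$ with index $\rho(a-1)+1$. As this lattice has
covolume $1$, the product $\prod_a|\alpha_a|^\rho$ is bounded. The index in (i)
is $|\det(x_b\alpha_a)|$, and
\[
   1\le|\det(x_b\alpha_a)|\le\big(\max_b|x_b|\big)^{\rho d}\prod_a|\alpha_a|^\rho .
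\]
This proves (i) and (iii). It also shows that the matrix with columns
$x_b\alpha_a/|\alpha_a|$, which has bounded entries in an orthonormal basis,
has a bounded inverse. This gives (ii).

Finally, we may assume $K\ge\max_b|x_b|^2$. The vectors $x_b\alpha_a$ with
$s_a<1/K$ then have norm less than $1$. They span an isotropic subspace, so
there are at most $\rho d/2$ of them. This proves (iv).
\end{proof}

Now let $(\psi_1,\dots,\psi_\nu):JC\to A^\nu$ be a surjective homomorphism, and
consider the lattice
\[
   M=\psi_1^*\OO\oplus\dots\oplus\psi_\nu^*\OO\subset\Hom(V_A,V)
\]
of rank $\rho\nu$. Each $f\in M$ is the pull-back by a homomorphism $JC\to A$.
It commutes with $*$, so its adjoints with respect to $\omega$ and to the Hodge
norm agree. Since $A$ is principally polarized, this adjoint $f^\dagger$ is a
morphism of integral Hodge structures. Thus $f^\dagger f'\in\OO$ for
$f,f'\in M$, and $\tr(f^\dagger f')$ is a positive definite integral bilinear
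form on $M$. We write $\det M\ge1$ for its determinant and
$q(f)=\tr(f^\dagger f)$.

The class of $\Theta$ is $\sum_j\xi_j\wedge*\xi_j$ for any orthonormal basis of
$V_A$ of the form $(\xi_j,*\xi_j)$. Hence the morphism $C\to A$ belonging to
$f$ pulls $\Theta$ back to a divisor of degree
\begin{equation}\label{eq-degree}
   \sum_j|f\xi_j|^2=\tfrac12\,q(f).
\end{equation}

\begin{lemma}\label{tensor}
With $\alpha_a$ and $K$ as in Lemma~\ref{reduction}, all $f_1,\dots,f_d\in M_\R$
satisfy
\[
   K^{-1}\sum_as_a\,q(f_a)\le\Big|\sum_af_a\alpha_a\Big|^2\le K\sum_as_a\,q(f_a).
\]
\end{lemma}

\begin{proof}
Let $\Psi=(\psi_1^*,\dots,\psi_\nu^*):V_A^\nu\to V$. The operator
$\Psi^\dagger\Psi$ is positive, self-adjoint, and given by a matrix over $\OO$.
Its positive square root $S$ is a polynomial in it, so $S$ is a matrix over
$\OO_\R$. Write $f_a=\Psi y_a$ with $y_a\in\OO_\R^\nu$, and let
$y_{a1},\dots,y_{a\nu}\in\OO_\R$ be the entries of $Sy_a$. Then
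\[
   \Big|\sum_af_a\alpha_a\Big|^2=\sum_{l=1}^\nu\Big|\sum_ay_{al}\alpha_a\Big|^2
   \qquad\text{and}\qquad q(f_a)=\sum_{l=1}^\nu|y_{al}|^2 .
\]
Apply Lemma~\ref{reduction}\,(ii) for each $l$.
\end{proof}


\section{Genus bounds for split Jacobians}

\begin{proof}[Proof of Thm.~\ref{thm-general}]
Put $n=\sum n_i\dim A_i$. Since $n\le g$, we may assume that $g$ is large in
terms of $k$. We may also assume $n\ge g/\log g$. We take
$\eta=1/(2000\kappa)$, so that Lemma~\ref{reduction} applies to every $A_i$
with $K=g^{1/1000}$. Put
\[
   P=K^5N^2\le g^{0.23}.
\]
As before, $c$ denotes absolute constants.

\medskip\noindent\emph{Step 1: the lattices.}
Let $\Lambda_i\subset H$ be the pull-back of $H^1(A_i^{n_i},\Z)$, let $W_i$ be
its real span, and put $W=\bigoplus W_i$. There are no non-zero homomorphisms
between distinct members of the list $A_1,\dots,A_r,B$. So the $W_i$ are
orthogonal to each other and to the pull-back of $H^1(B,\R)$. As $N$
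annihilates $\ker\psi$, the image of $\psi^*$ on integral cohomology contains
$NH$. It follows that $N\pi(H)\subset\bigoplus\Lambda_i$.

Let $\rho_i$, $d_i$, $\alpha_{ia}$, $s_{ia}$ and $M_i$ be the data of the
previous section for $JC\to A_i^{n_i}$, and put
\[
   H_0=\bigoplus_i\bigoplus_{a=1}^{d_i}M_i\,\alpha_{ia}\ \subset\ H\cap W .
\]
By Lemma~\ref{reduction}\,(i) there are positive integers $m_i\le K$ with
$m_i\Lambda_i\subset H_0$. The automorphism of $W$ which is multiplication by
$m_iN$ on $W_i$ has norm at most $KN$ and maps $\pi(H)$ into $H_0$. Therefore
the successive minima of $H_0$ are at most $KN$ times those of $\pi(H)$, and by
Lemma~\ref{covol-proj}
\begin{equation}\label{eq-H0}
   \covol(H_0)\le(KN)^{2n}.
\end{equation}

Choose linearly independent elements $f_{ij}\in M_i$, $1\le j\le\rho_in_i$,
which realize the successive minima of $M_i$. Let $\TT$ be the set of all $2n$
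triples $\tau=(i,a,j)$, and write
\[
   s_\tau=s_{ia},\qquad \mu_\tau=q(f_{ij})\ge1 .
\]
Let $\TT_1$ consist of the triples with $s_\tau<1/K$, and let $\TT_2$ be its
complement. By Lemma~\ref{reduction}\,(iv) we have $|\TT_1|\le n$.

By Lemma~\ref{tensor}, the squared Hodge norm on $H_0$ is within a factor $K$
of the orthogonal sum of the forms $s_{ia}q$. The squared successive minima of
this sum are the numbers $s_\tau\mu_\tau$. Ordering $\TT$ by increasing
$s_\tau\mu_\tau$, we may thus index the successive minima of $\pi(H)$ by $\TT$,
and we have $\lambda_\tau^2\ge s_\tau\mu_\tau/(K^3N^2)$. In particular
\begin{equation}\label{eq-minima}
   \lambda_\tau^2\ge\frac{s_\tau\mu_\tau}P\quad\text{for }\tau\in\TT_1,
   \qquad
   \lambda_\tau^2\ge\frac{\mu_\tau}P\quad\text{for }\tau\in\TT_2 .
\end{equation}

\medskip\noindent\emph{Step 2: the degrees $\mu_\tau$ are large.}
The vectors $f_{ij}\alpha_{ia}$ are linearly independent. So
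Lemma~\ref{castelnuovo} and \eqref{eq-degree} give, for all $x>0$,
\begin{equation}\label{eq-count}
   \#\{\tau\in\TT\mid\mu_\tau\le x\}\le5x^2 .
\end{equation}
Consequently every subset $\mathcal S\subset\TT$ with $l$ elements satisfies
\begin{equation}\label{eq-large}
   \prod_{\tau\in\mathcal S}\mu_\tau\ge\big(l!/5^l\big)^{1/2}.
\end{equation}

\medskip\noindent\emph{Step 3: a sublattice of small covolume.}
By Lemma~\ref{tensor} and Lemma~\ref{reduction}\,(iii),
\[
   \covol(H_0)^2\ge K^{-2n}\prod_i(\det M_i)^{d_i}\prod_{\tau\in\TT}s_\tau
   \ge K^{-4n}\prod_i(\det M_i)^{d_i}.
\]
With \eqref{eq-H0} this yields $\prod_i(\det M_i)^{d_i/2}\le K^{4n}N^{2n}$.

Let $L\subset H_0$ be the sum of those $M_i\alpha_{ia}$ for which $s_{ia}<1/K$.
It has rank at most $n$, and for each $i$ there are at most $d_i/2$ summands.
Using Lemma~\ref{tensor} again, together with $\det M_i\ge1$, we find
\[
   \covol(L)^2\le K^n\prod_i(\det M_i)^{d_i/2}\prod_{\tau\in\TT_1}s_\tau
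   \le P^n\prod_{\tau\in\TT_1}s_\tau .
\]
On the other hand, Thm.~\ref{thm-lattice}\,(i) and \eqref{eq-minima} give
\[
   \covol(L)^2\ge e^{-cg}
   \prod_{\tau\in\TT_1}\min\Big\{1,\frac{s_\tau\mu_\tau}P\Big\}
   \prod_{\tau\in\TT_2}\min\Big\{1,\frac{\mu_\tau}P\Big\}.
\]
By \eqref{eq-count} the last product is at least $P^{-5P^2}$, which exceeds
$e^{-g}$ for large $g$. Comparing the two estimates, we obtain
\begin{equation}\label{eq-small}
   \prod_{\tau\in\TT_1}\min\Big\{\frac1{s_\tau},\frac{\mu_\tau}P\Big\}
   \le e^{cg}P^n .
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
Apply Thm.~\ref{thm-lattice}\,(ii) with $m=\lfloor n/50\rfloor$. Because
$n\ge g/\log g$, at least $n-m$ triples satisfy $\lambda_\tau^2\le c\log^4g$.
We may take this constant to be at least $1$, and we put $R=cP\log^4g\ge P$.
By \eqref{eq-minima} and \eqref{eq-count}, at most $5R^2$ of these triples lie
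in $\TT_2$, and $5R^2\le m$ for large $g$. So there is a set
$\mathcal S\subset\TT_1$ with $l=n-2m\ge0.96\,n$ elements on which
$s_\tau\mu_\tau\le R$.

For $\tau\in\mathcal S$, the corresponding factor in \eqref{eq-small} is at
least $\mu_\tau/R$. Every other factor is at least $1/R$. As $|\TT_1|\le n$,
inequalities \eqref{eq-large} and \eqref{eq-small} give
\[
   \big(l!/5^l\big)^{1/2}\le e^{cg}(PR)^n .
\]
We take logarithms. Since $\log l\ge\log g-c\log\log g$ and
$\log(PR)\le0.46\log g+c\log\log g$, it follows that
\[
   0.48\,n\log g\le cg+0.46\,n\log g+cn\log\log g .
\]
For large $g$ this implies $n\log g\le100\,cg$, as required.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm-elliptic}]
An elliptic curve without complex multiplication has discriminant $2$. Let $c$
and $\eta$ be the constants of Thm.~\ref{thm-general} for $k=1$. Choose
$g_0\ge2$ such that $g_0^\eta\ge2$ and $\log g_0>c$. If $g>\max\{g_0,N^9\}$,
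then Thm.~\ref{thm-general} applies with $B=0$ and gives $g\le cg/\log g<g$,
which is absurd.

For the last assertion, an isogeny $E_1\to E_2$ of degree $d$ induces an
isogeny $E_1^a\times E_2^b\to E_2^{a+b}$ whose exponent divides $d$.
\end{proof}


\end{document}
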